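\documentclass{amsart}
\usepackage{amssymb}

\newcommand\N{\mathbb{N}}
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\pow{\mathcal{P}}
\newcommand\fin{\mathit{fin}}
\newcommand\CH{\mathsf{CH}}
\newcommand\ZFC{\mathsf{ZFC}}
\newcommand\OCAMA{\mathsf{OCA}_T+\mathsf{MA}_{\aleph_1}}
\newcommand\Ex{\operatorname{Ex}}
\newcommand\diam{\operatorname{diam}}
\newcommand\vol{\operatorname{vol}}
\newcommand\dom{\operatorname{dom}}
\newcommand\eps{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{$G^*$, $\nu G$, and quasi-isometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finitely generated group. It acts on its \v{C}ech-Stone remainder $G^*$, and the largest Hausdorff quotient of the orbit space is the Higson corona $\nu G$.

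We prove in $\ZFC$ that two finitely generated groups have homeomorphic Higson coronas if and only if they are quasi-isometric. This was known under $\OCAMA$, and the analogous statement for metric spaces is false under $\CH$. It follows that the uniform Roe corona of a finitely generated group also determines its quasi-isometry type.

We also prove that, unless $G$ is virtually cyclic, every autohomeomorphism of $G^*$ that commutes with the action is trivial. For $G=\Z$ this fails under $\CH$, by the theorem that underlies the order-reversing autohomeomorphism of $[0,\infty)^*$ found by Brian, Dow and Hart.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finitely generated group, with the discrete topology, and let $G^*=\beta G\setminus G$. Right multiplication extends to an action of $G$ on $G^*$. The invariant continuous functions on $G^*$ come from the \emph{slowly oscillating} functions on $G$: the bounded $f:G\to\R$ such that $f(xg)-f(x)\to0$ as $x\to\infty$, for every $g\in G$. These functions determine a compactification of $G$, and its remainder $\nu G$ is the \emph{Higson corona} of $G$. Thus $\nu G$ is the largest Hausdorff quotient of the orbit space $G^*/G$. A quasi-isometry between two groups induces a homeomorphism between their Higson coronas; see \cite{Roe}.

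Under the Continuum Hypothesis ($\CH$) remainders tend to forget a good deal about the spaces they come from. Brian \cite{Brian} proved that $\CH$ makes the shift on $\N^*$ conjugate to its inverse. Brian, Dow and Hart \cite{BDH} proved that under $\CH$ every autohomeomorphism of $\N^*$ lifts to $(\N\times[0,1])^*$, and deduced that $[0,\infty)^*$ has an order-reversing autohomeomorphism. We prove two theorems of $\ZFC$ that go in the opposite direction. The first says that the Higson corona of a group forgets nothing about its large-scale geometry.

\begin{theorem}\label{thm:main}
Two finitely generated groups have homeomorphic Higson coronas if and only if they are quasi-isometric.
\end{theorem}

The closest earlier result is due to Vignati \cite{Vignati}: $\OCAMA$ implies that uniformly locally finite metric spaces with homeomorphic Higson coronas are coarsely equivalent. In that generality some extra axiom is necessary. Protasov \cite{Protasov} showed that under $\CH$ all unbounded proper metric spaces of asymptotic dimension zero have the same corona, namely $\N^*$. Theorem~\ref{thm:main} removes the extra axioms for all finitely generated groups, with no assumption of finite presentability, exactness, or finite asymptotic dimension. So growth rate, amenability and hyperbolicity, for example, are topological invariants of $\nu G$ in every model of set theory.

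There is a similar story for uniform Roe coronas. The uniform Roe corona of $G$ is the quotient by the compact operators of the C*-algebra generated on $\ell^2(G)$ by $\ell^\infty(G)$ and the right translations. Forcing axioms imply that the uniform Roe corona of a uniformly locally finite space determines the space up to coarse equivalence \cite{BFV,BBFKVW}, and Brian and Farah \cite{BF} showed that this fails under $\CH$. For groups it cannot fail.

\begin{corollary}
Finitely generated groups with isomorphic uniform Roe coronas are quasi-isometric.
\end{corollary}

\begin{proof}
The centre of the uniform Roe corona of $G$ is $C(\nu G)$, as noted in \cite{BBFVW}. Indeed, by the Johnson--Parrott theorem \cite{JP} an operator that commutes with $\ell^\infty(G)$ modulo the compact operators is a compact perturbation of some $f\in\ell^\infty(G)$, and $f$ commutes in the same sense with the right translations exactly when it is slowly oscillating.
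\end{proof}

Our second theorem is about $G^*$ itself. The space $\Z^*$ consists of two copies of $\N^*$, on which the generator acts as the shift and as its inverse. Brian's theorem therefore gives, under $\CH$, an autohomeomorphism of $\Z^*$ that commutes with the action and exchanges the two halves. It is not \emph{trivial}, that is, it is not induced by a bijection between cofinite sets (see \cite{Brian}). Only virtually cyclic groups can behave in this way.

\begin{theorem}\label{thm:action}
Let $G$ be a finitely generated group that is not virtually cyclic. Then every autohomeomorphism of $G^*$ that commutes with the right action of $G$ is trivial. If $G$ has one end, then every such autohomeomorphism is a left translation.
\end{theorem}

For instance, the only autohomeomorphisms of $(\Z^2)^*$ that conjugate both coordinate shifts to their inverses are those induced by the maps $x\mapsto a-x$.

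Our starting point is the observation in \cite[Section~2]{BDH} that an autohomeomorphism of $(\N\times[0,1])^*$ induces an automorphism of $\pow(\N)/\fin$. In Section~\ref{sec:shadows} we show that a homeomorphism of Higson coronas likewise induces an isomorphism of copies of $\pow(\N)/\fin$, for every family of finite connected sets that drift apart. In Section~\ref{sec:slim} we show that this isomorphism is trivial if the family is thin enough for each of its members to be joined to infinity by a ray of its own. Infinite families of rays have been used before, as obstructions to countable saturation, by Farah and Vignati \cite{FV} and by Brian and Farah \cite{BF}.

A net in an amenable group is far too thick for this. We get around that in Section~\ref{sec:proof} by giving each point of a net an address that is written on a thin set, and this proves Theorem~\ref{thm:main}. Theorem~\ref{thm:action} is proved in Section~\ref{sec:action}.

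\section{More on $\nu G$}\label{sec:shadows}

Every group comes with a finite symmetric generating set, and with the Cayley graph whose edges join $x$ to $xs$ for generators $s$. The graph metric $d$ is left-invariant. We write $|x|=d(e,x)$, we let $B(A,t)$ be the set of points at distance at most $t$ from $A$, and we put $\vol(t)=|B(e,t)|$. A subset of a group is \emph{connected} if it induces a connected subgraph, and \emph{$t$-separated} if its points are at mutual distances at least $t$.

``Almost all'' means all but finitely many, and $=^*$ and $\subseteq^*$ have their usual meanings. For an indexed family $\langle T_i:i\in I\rangle$ and $A\subseteq I$ we write $T_A=\bigcup_{i\in A}T_i$.

If $\Phi:\pow(I)/\fin\to\pow(J)/\fin$ is an isomorphism, then $\Phi(A)$ denotes any representative of the image of the class of $A$. We call $\Phi$ \emph{trivial on $A$} if there is an injection $f$, defined almost everywhere on $A$, such that $\Phi(X)=^*f[X]$ for all $X\subseteq A$. We call it \emph{trivial} if it is trivial on $I$. We use two standard facts about finite-to-one maps $f,g:I\to J$ between countable sets. If $f^{-1}[A]=^*g^{-1}[A]$ for all $A$, then $f=g$ almost everywhere. And if $A\mapsto f^{-1}[A]$ induces an isomorphism of the quotient algebras, then $f$ is an \emph{almost bijection}: it restricts to a bijection between cofinite sets.

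For $A\subseteq G$ let $\nu A$ be the set of points of $\nu G$ in the closure of $A$. It is empty if and only if $A$ is finite. Say that $A$ and $B$ \emph{diverge} if for each $t$ only finitely many pairs $(a,b)\in A\times B$ satisfy $d(a,b)\le t$. Then
\[
\nu A\cap\nu B=\emptyset\quad\text{if and only if}\quad\text{$A$ and $B$ diverge};
\]
see \cite{DKU}. (Disjoint nonempty diverging sets are separated by the slowly oscillating function $d(x,A)/(d(x,A)+d(x,B))$.)

We write $\Ex B=\nu G\setminus\nu(G\setminus B)$. This set is open in $\nu G$ and contained in $\nu B$, and $\nu A\subseteq\Ex B$ implies $A\subseteq^*B$. Every continuous function on a closed subset of $\nu G$ extends to the compactification. Taking the set where a suitable extension exceeds $\frac12$ gives the following two facts.
\begin{itemize}
\item[(H1)] If $K\subseteq O\subseteq\nu G$, with $K$ closed and $O$ open, then $K\subseteq\Ex B$ and $\nu B\subseteq O$ for some $B\subseteq G$.
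\item[(H2)] If $E\subseteq G$ and $K$ is clopen in $\nu E$, then there is $D\subseteq E$ with $\nu D=K$ and $\nu(E\setminus D)=\nu E\setminus K$. In particular, only finitely many edges join $D$ to $E\setminus D$.
\end{itemize}

A \emph{system} in $G$ is a family $T=\langle T_i:i\in I\rangle$ of nonempty finite connected sets, with $I$ countably infinite, such that for each $t$ there are only finitely many pairs $i\ne j$ with $d(T_i,T_j)\le t$. We regard a subset of $G$ as the family of its singletons, so it makes sense to say that a set is a system. If $T$ is a system then $T_A$ and $T_{I\setminus A}$ diverge for every $A$. Together with (H2) this shows that $A\mapsto\nu T_A$ is an isomorphism from $\pow(I)/\fin$ onto the clopen algebra of $\nu T_I$.

If $w:I\to\N$ tends to infinity, we put $T^w_i=B(T_i,w_i)$. Then $\nu T_A\subseteq\Ex T^w_A$ for all $A$. If $w$ grows slowly enough then $T^w$ is again a system, and $\nu T^w_I$ lies inside any prescribed neighbourhood of $\nu T_I$.

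Now fix a homeomorphism $H:\nu G\to\nu G'$. A \emph{shadow} of a system $T$ in $G$ consists of a system $F=\langle F_j:j\in J\rangle$ in $G'$ and an isomorphism $\Phi:\pow(I)/\fin\to\pow(J)/\fin$ such that
\[
H[\nu T_A]\subseteq\Ex F_{\Phi(A)}\qquad\text{for all }A\subseteq I.
\]
Shadows of systems in $G'$ are defined in the same way, using $H^{-1}$. A shadow of $T$ restricts to a shadow of every subsystem of $T$.

\begin{lemma}\label{lem:shadow}
Suppose that $T$ and $T^w$ are systems. Then $T$ has a shadow $(F,\Phi)$ such that $(T^w,\Phi^{-1})$ is a shadow of $F$.
\end{lemma}

We call such a shadow \emph{$w$-tight}.

\begin{proof}
Using (H1), choose $E\subseteq E^+\subseteq G'$ with
\[
H[\nu T_I]\subseteq\Ex E,\qquad \nu E\subseteq\Ex E^+,\qquad \nu E^+\subseteq H[\Ex T^w_I].
\]
Then choose $w'\le w$, tending to infinity, and $E_0\subseteq E$ with
\[
H[\nu T_I]\subseteq\nu E_0\subseteq H[\nu T^{w'}_I]\subseteq\nu E.
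\]
Let $\langle C_l:l\in L\rangle$ list the components of $E^+$. For each $t$, almost every $x\in E$ satisfies $B(x,t)\subseteq E^+$. Hence $E\cap C_S$ and $G'\setminus C_S$ diverge for every $S\subseteq L$. So $\nu(E\cap C_S)$ is clopen in $\nu E$ and contained in $\Ex C_S$, and the equation
\[
H[\nu T_{\Psi(S)}]=H[\nu T_I]\cap\nu(E\cap C_S)
\]
defines a homomorphism $\Psi:\pow(L)\to\pow(I)/\fin$.

We first check that $\Psi(S)$ is finite if and only if $E_0\cap C_S$ is finite. If $E_0\cap C_S$ is finite then $H[\nu T_I]\subseteq\nu(E\setminus C_S)$, so $\Psi(S)$ is finite. If it is infinite then $H[\nu T^{w'}_I]\cap\nu(E\cap C_S)$ is nonempty and clopen in $H[\nu T^{w'}_I]$. It therefore equals $H[\nu T^{w'}_A]$ for an infinite $A$, and $A\subseteq^*\Psi(S)$.

For $A\subseteq I$ use (H2) to choose $D_A\subseteq E^+$ such that
\[
\nu D_A\subseteq H[\nu T^w_A]\qquad\text{and}\qquad\nu(E^+\setminus D_A)\subseteq H[\nu T^w_{I\setminus A}].
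\]
Only finitely many edges of $E^+$ leave $D_A$.

Let $L_\infty$ be the set of $l$ for which $C_l$ is infinite. We claim that $\Psi(L_\infty)$ is finite. If not, take an uncountable almost disjoint family of infinite subsets of $\Psi(L_\infty)$. For $A$ in this family, $H[\nu T_A]$ lies in $\nu C_{L_\infty}$ and misses $\nu(E^+\setminus D_A)$, so $D_A\cap C_{L_\infty}$ is infinite. As $D_A$ splits only finitely many components, $D_A\cap C_l$ is infinite for some $l$. The sets $D_A$ are pairwise almost disjoint, so this yields uncountably many different sets $D_A\cap C_l$. But a countable connected graph has only countably many subsets with finite edge boundary. This proves the claim.

Let $J$ be the set of $l\notin L_\infty$ such that $C_l$ meets $E_0$, and put $F_j=C_j$ for $j\in J$. By the above, $\Psi(L\setminus J)$ is finite and $\Psi$ induces an embedding of $\pow(J)/\fin$ into $\pow(I)/\fin$. Given $A\subseteq I$, let $S=\{j\in J:F_j\subseteq D_A\}$. Then $F_{J\setminus S}\cap D_A$ is finite, so
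\begin{equation}\label{eq:back}
\nu F_S\subseteq H[\nu T^w_A]\qquad\text{and}\qquad\nu F_{J\setminus S}\subseteq H[\nu T^w_{I\setminus A}].
\end{equation}
It follows that $\Psi(S)=^*A$. So the embedding is an isomorphism. Let $\Phi$ be its inverse.

Now \eqref{eq:back} holds for every $S\subseteq J$, with $A=\Psi(S)$. Hence $F_S$ and $F_{J\setminus S}$ always diverge, and this implies that $F$ is a system. We have $H[\nu T_A]\subseteq\nu(E\cap F_{\Phi(A)})\subseteq\Ex F_{\Phi(A)}$. Finally, $H^{-1}[\nu F_{\Phi(A)}]$ lies in $\nu T^w_A\cap\Ex T^w_I$, which is contained in $\Ex T^w_A$.
\end{proof}

The isomorphism $\Phi$ need not, on the face of it, come from a function. Still, it turns inclusions between systems into functions.

\begin{lemma}\label{lem:functor}
Let $(F,\Phi)$ be a shadow of $T$ and $(\tilde F,\tilde\Phi)$ a shadow of $\tilde T$, the index sets being $I,J$ and $\tilde I,\tilde J$. Let $\pi:I\to\tilde I$ satisfy $T_i\subseteq\tilde T_{\pi(i)}$ for all $i$. Then there is a finite-to-one map $\hat\pi:J\to\tilde J$ such that $F_j$ meets $\tilde F_{\hat\pi(j)}$ for almost all $j$, and
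\[
\Phi(\pi^{-1}[A])=^*\hat\pi^{-1}[\tilde\Phi(A)]\qquad\text{for all }A\subseteq\tilde I.
\]
If $\pi$ is injective, then $\hat\pi$ is an almost bijection from $J$ to $\tilde\Phi(\pi[I])$, and $\hat\pi[\Phi(A)]=^*\tilde\Phi(\pi[A])$ for all $A\subseteq I$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:shadow}, with $w$ slow enough, $T$ has a shadow $(\langle E_l:l\in L\rangle,\Theta)$ such that $\nu E_L\subseteq\Ex F_J\cap\Ex\tilde F_{\tilde J}$. Being connected, almost every $E_l$ lies in a single set $F_{\alpha(l)}$ and in a single set $\tilde F_{\beta(l)}$. The maps $\alpha$ and $\beta$ are finite-to-one.

Let $A\subseteq\tilde I$, and suppose that $\Theta(\pi^{-1}[A])\setminus\beta^{-1}[\tilde\Phi(A)]$ is infinite. Write this set as $\Theta(A_0)$, with $A_0\subseteq\pi^{-1}[A]$. The nonempty set $H[\nu T_{A_0}]$ then lies both in $\nu\tilde F_{\tilde\Phi(A)}$ and in $\nu\tilde F_{\tilde J\setminus\tilde\Phi(A)}$, which is impossible. Applying this to $A$ and to its complement we get $\Theta(\pi^{-1}[A])=^*\beta^{-1}[\tilde\Phi(A)]$.

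In the same way $\Theta(A)=^*\alpha^{-1}[\Phi(A)]$ for $A\subseteq I$. So $\alpha$ is an almost bijection, and $\hat\pi=\beta\circ\alpha^{-1}$ is as required. If $\pi$ is injective, then $\hat\pi$ maps almost all of $J$ into $\tilde\Phi(\pi[I])$, and taking preimages under $\hat\pi$ is an isomorphism from $\pow(\tilde\Phi(\pi[I]))/\fin$ onto $\pow(J)/\fin$. This gives the last assertion.
\end{proof}

In particular, whether $\Phi$ is trivial depends only on $T$ and not on the shadow. If it is, we call $T$ \emph{trivial}. The lemma also shows that if $T_i\subseteq\tilde T_i$ for all $i$, then $T$ is trivial if and only if $\tilde T$ is. Any shadow of a trivial system can be re-indexed, after a finite change, so that $J=I$ and $\Phi$ is the identity. We then call it \emph{aligned}.

\section{Slim sets are trivial}\label{sec:slim}

All triviality in this paper comes from the following lemma.

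\begin{lemma}\label{lem:rays}
Let $Z$ and $J$ be countably infinite, let $I=Z\times\N$, and let $\sigma(z,m)=(z,m+1)$. Suppose that $\Phi:\pow(I)/\fin\to\pow(J)/\fin$ is an isomorphism and that $\tau$ is an injection from a cofinite subset of $J$ into $J$, with $\Phi(\sigma[A])=^*\tau[\Phi(A)]$ for all $A$. Then $\Phi$ is trivial on $Z\times\{0\}$.
\end{lemma}

\begin{proof}
Let $J_0=\Phi(Z\times\{0\})$. The range of $\tau$ is almost equal to $J\setminus J_0$, and we may assume that it misses $J_0$. View $\sigma$ and $\tau$ as graphs, and call a set \emph{invariant} if only finitely many edges leave it. For $A\subseteq I$ this means $\sigma[A]=^*A\setminus(Z\times\{0\})$, and for $B\subseteq J$ it means $\tau[B]=^*B\setminus J_0$. So $\Phi$ restricts to an isomorphism between the two algebras of invariant sets.

Modulo finite sets, the invariant subsets of $I$ are the sets $X\times\N$ with $X\subseteq Z$. They form an atomic algebra whose atoms are the sets $\{z\}\times\N$. Hence the graph of $\tau$ has only finitely many finite components, because a union of infinitely many would have no atom below it.

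So for almost all $j\in J_0$ the component of $j$ is an infinite ray $O_j=\{j,\tau(j),\tau^2(j),\dots\}$. It is an atom, say $O_j=^*\Phi(\{f(j)\}\times\N)$, and $f$ is injective. For $B\subseteq\dom f$ the atoms below $O_B$ are exactly the $O_j$ with $j\in B$. Therefore $\Phi(f[B]\times\N)=^*O_B$. Intersecting with $J_0$ gives $\Phi(f[B]\times\{0\})=^*B$. It follows that the range of $f$ is cofinite and that $f^{-1}$ induces $\Phi$ on $Z\times\{0\}$.
\end{proof}

To apply the lemma we need many rays. For the rest of this section the groups are not virtually cyclic; in particular they are infinite. Such a group is of one of two types.
\begin{itemize}
\item[(P)] It has polynomial growth. Then it is virtually nilpotent \cite{Gromov}. Hence it is finitely presented, it has one end, and $\vol(2t)/\vol(t)$ is bounded.
\item[(S)] It does not have polynomial growth. Then $\vol(t)/t^k\to\infty$ for every $k$ \cite{Gromov,vdDW}. By a theorem of Varopoulos \cite[Chapter~VI]{VSC}, the $t$-step transition probabilities of the simple random walk then satisfy $p_t(x,y)\le C(1+t)^{-5}$ for some constant $C$.
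\end{itemize}

For a finite set $K$, let $\partial K$ be the set of points of $K$ that have a neighbour outside $K$. The first half of the next lemma is due to Babson and Benjamini \cite{BB}, and the proof we give is Tim\'ar's \cite{Timar}.

\begin{lemma}\label{lem:cuts}
For a group $G$ of type \textup{(P)} there is $\ell\ge1$ with the following property. If $K$ is finite and nonempty, and both $K$ and $G\setminus K$ are connected, then any two points of $\partial K$ are joined by a chain in $\partial K$ with steps of length at most $\ell$. Moreover, $\diam K\le2\diam\partial K$.
\end{lemma}

\begin{proof}
Let $\ell$ bound the lengths of the relators in a finite presentation. Suppose that $\partial K$ splits into nonempty sets $X$ and $Y$ with $d(X,Y)>\ell$. Colour red the edges that join $X$ to $G\setminus K$. A closed walk of length at most $\ell$ crosses between $K$ and $G\setminus K$ an even number of times and cannot visit both $X$ and $Y$. So it uses an even number of red edges, and hence so does every closed walk. But there is a closed walk that leaves $K$ once, from $X$, and returns once, through $Y$. This is a contradiction.

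Every $x\in K$ lies on a two-way infinite geodesic, which meets $\partial K$ on both sides of $x$. So $d(x,\partial K)\le\frac12\diam\partial K$, and the last assertion follows.
\end{proof}

Call an infinite set $Z\subseteq G$ \emph{slim} if, for every $\eps>0$, almost all $z\in Z$ satisfy
\begin{equation}\label{eq:slim}
|Z\cap B(z,t)|\le1+\eps t\qquad\text{for all }t\ge0.
\end{equation}
A slim set is a system, and every infinite set has a slim subset. A \emph{linkage} of $Z$ is a family $\langle T_{z,m}:(z,m)\in Z\times\N\rangle$ that can be split into finitely many systems and satisfies $z\in T_{z,0}$ and $T_{z,m}\cap T_{z,m+1}\ne\emptyset$ for all $z$ and $m$.

\begin{lemma}\label{lem:linkage}
Every slim set $Z$ has a cofinite subset that has a linkage.
\end{lemma}

\begin{proof}[Proof for type \textup{(S)}]
For $t\ge1$ let $\lambda(t)$ be the largest integer $k$ with $\vol(k)\le t$. Then $\lambda(t)\to\infty$ and $\lambda(t)\le t/2$. Start independent simple random walks $X^z$ at the points $z\in Z$. For distinct $y,z\in Z$, at distance $D$ from each other, let $\mathcal E_{y,z}$ be the event that
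\[
d(X^y_m,X^z_n)\le\lambda(m+n+D)\qquad\text{for some $m$ and $n$}.
\]
Put $t=\max\{m,n\}$. The inequality can hold only if $D\le m+n+\frac12(m+n+D)$, so only if $D\le6t$. In that case, conditioning on the walk that has made fewer steps shows that its probability is at most $\vol(\lambda(8t))\cdot Ct^{-5}\le8Ct^{-4}$. Hence
\[
\Pr(\mathcal E_{y,z})\le\sum_{t\ge D/6}(2t+1)\,8Ct^{-4}\le C'D^{-2}.
\]

If $z$ satisfies \eqref{eq:slim}, then its $k$th nearest neighbour in $Z$ is at distance at least $k/\eps$, so $\sum_{y\ne z}d(y,z)^{-2}\le2\eps^2$. After removing finitely many points from $Z$ we therefore have $\sum_{y\ne z}\Pr(\mathcal E_{y,z})\le\frac18$ for every $z$.

The event $\mathcal E_{y,z}$ is independent of the family of events that involve neither $y$ nor $z$, and the remaining events have total probability at most $\frac14$. The Lov\'asz Local Lemma \cite[Lemma~5.1.1]{AS}, with weights $2\Pr(\mathcal E_{y,z})$, shows that any finitely many of the events can be avoided simultaneously. The events are open subsets of the compact space of all families of walks, so there is one family of walks that avoids them all.

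Each walk in this family tends to infinity, since $d(y,X^z_n)>\lambda(n+D)$. For each $z$ choose times $0=t_0<t_1<\cdots$ such that, from time $t_{m+1}$ on, $X^z$ stays at distance at least $m+|z|$ from its positions up to time $t_m$. Let $T_{z,m}$ be the set of positions of $X^z$ during $[t_m,t_{m+1}]$.

A bound on $d(X^y_m,X^z_n)$, for $y\ne z$, gives a bound on $m$, $n$ and $d(y,z)$, and so leaves only finitely many possibilities for $y$, $z$, $m$ and $n$. Together with the choice of the times, this shows that the sets $T_{z,m}$ with $m$ even form a system, and so do those with $m$ odd.
\end{proof}

\begin{proof}[Proof for type \textup{(P)}]
Let $q(t)$ be the infimum of $\diam K/|Z\cap K|$ over all finite $K$ that contain at least two points of $Z$ and at least one point $x$ with $|x|\ge t$. If $K$ contains a point of $Z$ that satisfies \eqref{eq:slim}, then this ratio is at least $1/(2\eps)$. Otherwise $Z\cap K$ lies in a fixed finite set, and $\diam K$ is large when $t$ is. So $q(t)\to\infty$, and after removing finitely many points from $Z$ we have $q(0)\ge10\ell$. Hence there is a $\frac1{100}$-Lipschitz function $\rho:G\to[\ell,\infty)$ that tends to infinity and satisfies $\rho(x)\le q(|x|)/10$. For finite $K$ we then have
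\begin{equation}\label{eq:rho}
|Z\cap K|\le\frac{\diam K}{10\max_K\rho}\qquad\text{whenever }|Z\cap K|\ge2.
\end{equation}

Let $N\subseteq G$ be maximal subject to $d(p,p')\ge\min\{\rho(p),\rho(p')\}$ for distinct $p,p'\in N$. Assign each point of $G$ to the nearest point of $N$, breaking ties by a fixed enumeration of $N$. This partitions $G$ into connected \emph{cells}, and the cell with centre $p$ lies in $B(p,2\rho(p))$. Join two cells if an edge of $G$ joins them. The resulting \emph{cell graph} is connected and locally finite.

We claim that if $K$ is a finite union of cells, and $b$ edges of the cell graph leave it, then $|Z\cap K|\le b$. We may assume that $K$ is connected. Adding the finite components of its complement, we may also assume that $G\setminus K$ is connected. The claim is clear if $|Z\cap K|\le1$. Otherwise note that $\partial K$ is covered by at most $b$ cells inside $K$. Lemma~\ref{lem:cuts} gives
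\[
\diam K\le2b\bigl(4\max\nolimits_K\rho+\ell\bigr)\le10b\max\nolimits_K\rho,
\]
and the claim follows from \eqref{eq:rho}.

By the claim and the edge version of Menger's theorem, for every finite union of cells $K$ there are edge-disjoint paths in the cell graph, one for each $z\in Z\cap K$, that lead from the cell of $z$ out of $K$. Passing to a pointwise limit we get edge-disjoint rays, one for each $z\in Z$. Let $T_{z,m}$ be the union of the $m$th and the $(m+1)$st cells on the ray of $z$.

Say that two of these sets \emph{conflict} if their distance is at most the minimum of $\rho$ on their union. Let $p$ be the centre of a cell of $T_{z,m}$. All cells of sets that conflict with $T_{z,m}$ have their centres in $B(p,50\rho(p))$, and within this ball $N$ is $\frac12\rho(p)$-separated. Since $\vol(2t)/\vol(t)$ is bounded, the number of these centres is bounded independently of $p$. So the graph of conflicts has bounded degree, and it has a proper colouring with finitely many colours. As $\rho$ tends to infinity, each infinite colour class is a system. The finite classes can be added to any infinite one.
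\end{proof}

We return to the homeomorphism $H:\nu G\to\nu G'$. The remaining results of this section hold equally with the roles of $G$ and $G'$ exchanged.

\begin{proposition}\label{prop:slim}
Every slim set is trivial.
\end{proposition}

\begin{proof}
We may assume that the slim set $Z$ has a linkage $\langle T_i:i\in I\rangle$, where $I=Z\times\N$. Split $I$ into sets $I_1,\dots,I_k$ that index systems, and take a shadow of each. Their isomorphisms combine into one isomorphism $\Phi:\pow(I)/\fin\to\pow(J)/\fin$.

Choose $p_i\in T_i\cap T_{\sigma(i)}$ for each $i$, and let $I_{ab}=I_a\cap\sigma^{-1}[I_b]$. If $I_{ab}$ is infinite then $\langle\{p_i\}:i\in I_{ab}\rangle$ is a system. Apply Lemma~\ref{lem:functor} to it twice, once with the inclusion $I_{ab}\to I_a$ and once with $\sigma:I_{ab}\to I_b$. We obtain an almost bijection $\tau_{ab}$ from $\Phi(I_{ab})$ to $\Phi(\sigma[I_{ab}])$ such that $\tau_{ab}[\Phi(A)]=^*\Phi(\sigma[A])$ for $A\subseteq I_{ab}$.

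Together these maps form a map $\tau$ as in Lemma~\ref{lem:rays}. So $\Phi$ is trivial on $Z\times\{0\}$. Since $z\in T_{z,0}$, Lemma~\ref{lem:functor} shows that each of the sets $\{z:(z,0)\in I_a\}$ is finite or trivial. Hence $Z$ is trivial.
\end{proof}

The proposition lets us compare the sizes of finite sets in $G$ and in $G'$. Call a set $Z$ \emph{$s$-radial} if there is a point $o$ such that $|d(o,y)-d(o,z)|\ge s$ for all distinct $y,z\in Z$. Such a set meets every ball of radius $t$ in at most $1+2t/s$ points.

\begin{lemma}\label{lem:size}
Let $\langle P_n\rangle$ be an aligned shadow of a system $\langle E_n\rangle$, and let $s_n$ be integers that tend to infinity. Then $\diam E_n<s_n|P_n|$ for almost all $n$.
\end{lemma}

\begin{proof}
Suppose not. Since $E_n$ is connected, for infinitely many $n$ it contains an $s_n$-radial set $Z_n$ of size $|P_n|+1$. Among these $n$ choose $n_1<n_2<\cdots$ such that $s_{n_l}\ge2^{l+2}$ and such that $E_{n_l}$ is at distance at least $2^{l+1}(1+\sum_{i<l}|Z_{n_i}|)$ from all other $E_n$. Let $Z=\bigcup_lZ_{n_l}$.

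A ball of radius $t$ around a point of $Z_{n_l}$ contains at most $1+2^{-l-1}t$ points of $Z_{n_l}$, at most $2^{-l-1}t$ points of the earlier sets, and at most $2^{-i}t$ points of $Z_{n_i}$ for each $i>l$. So $Z$ is slim, and it has an aligned shadow $\langle F_z:z\in Z\rangle$.

Apply Lemma~\ref{lem:functor} to the map $\pi$ that sends $Z_{n_l}$ to $n_l$. Both shadows are aligned, so $\hat\pi=\pi$ almost everywhere. For large $l$ the sets $F_z$ with $z\in Z_{n_l}$ are therefore pairwise disjoint and all meet $P_{n_l}$. But there are $|P_{n_l}|+1$ of them.
\end{proof}

A sequence of nonempty finite sets $P_n$ \emph{tends to infinity} if $d(e,P_n)\to\infty$. Let $\langle P_n:n\in S\rangle$ and $\langle Q_n:n\in S\rangle$ tend to infinity in $G$ and in $G'$, respectively. We say that these sequences \emph{touch} each other if $H[\nu P_A]$ meets $\nu Q_A$ for every infinite $A\subseteq S$. A system touches each of its aligned shadows. Touching is preserved when the sets are enlarged, provided they still tend to infinity.

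\begin{lemma}\label{lem:touch}
Let $\langle T_n\rangle$ be a sequence of connected sets that touches both $\langle P_n\rangle$ and $\langle Q_n\rangle$. If $|T_n|\le m_n$ and $m_n\to\infty$, then $d(P_n,Q_n)\le m_n^{3/2}$ for almost all $n$.
\end{lemma}

\begin{proof}
Otherwise pass to a subsequence on which the inequality always fails. Passing to a further subsequence, we may assume that $T$ is a system and that some choice of points from the $T_n$ is slim. Then $T$ is trivial.

Take $w$ so slow that $T^w$ is a system and $|T^w_n|\le m_n^{5/4}$, and let $\langle F_n\rangle$ be a $w$-tight aligned shadow of $T$. Then $T^w$ is an aligned shadow of $F$, so Lemma~\ref{lem:size} gives $\diam F_n\le m_n^{3/2}$ for almost all $n$.

Pass to a subsequence once more, so that $F_n$ misses $P_k\cup Q_k$ whenever $k\ne n$. For every infinite $A$ the set $\Ex F_A$ meets $\nu P_A$, and so $F_A$ meets $P_A$. Hence $F_n$ meets $P_n$ for almost all $n$. The same holds for $Q_n$, and we have a contradiction.
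\end{proof}

\section{A proof of Theorem~\ref{thm:main}}\label{sec:proof}

Let $H:\nu G\to\nu G'$ be a homeomorphism. By (H2), the clopen subsets of $\nu G$ correspond to the subsets of $G$ with finite edge boundary, modulo finite sets. So $G$ and $G'$ have the same number of ends. The groups with no ends are the finite groups, and those with two ends are the infinite virtually cyclic groups, which are all quasi-isometric to $\Z$. We may therefore assume that neither group is virtually cyclic. In this section $\vol$ refers to $G$.

\subsection*{A finite version of the problem}

Let $r$ and $R$ be positive integers. An \emph{$(r,R)$-equivalence} is a map $g$ from $B(e,R)\subseteq G$ to $G'$ such that $g(e)=e$ and, for all $x$ and $y$ in its domain,
\begin{itemize}
\item[(E1)] $d(g(x),g(y))\le(d(x,y)+2r)^2$,
\item[(E2)] $d(x,y)\le(d(g(x),g(y))+2r)^2$, and
\item[(E3)] every point of $B(e,\sqrt R)\subseteq G'$ is within $r^2$ of the range of $g$.
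\end{itemize}

Suppose that for one value of $r$ there are $(r,R)$-equivalences with $R$ arbitrarily large. By (E1) some sequence of them converges pointwise to a map $g:G\to G'$, which satisfies (E1) and (E2). Its range is $r^2$-dense, because (E2) confines the witnesses to (E3), for a given point of $G'$, to a finite set. So $g$ is Lipschitz and has a Lipschitz coarse inverse: it is a quasi-isometry.

Assume that $G$ and $G'$ are not quasi-isometric. Then for every $r$ we can fix $R(r)\ge r^2$ such that there is no $(r,R(r))$-equivalence. We shall construct one nonetheless. We have no control over the growth of $R(r)$, and this is the main difficulty.

\subsection*{Configurations and selectors}

Choose $x_n\in G$ with $|x_n|=4^n$, and let $B_n=B(x_n,n)$. These balls form a system. From now on we freely disregard finitely many values of $n$.

\begin{lemma}\label{lem:radial}
Let $S\subseteq\N$ be infinite. For $n\in S$ let $Z_n\subseteq B_n$ be nonempty and $s_n$-radial, where $s_n\to\infty$. Then $Z_S$ is slim.
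\end{lemma}

\begin{proof}
We may assume that $s_n\ge1$, so that $|Z_n|\le2n+1$. Let $z\in Z_n$. If $B(z,t)$ meets no $B_m$ with $m\ne n$, then it contains at most $1+2t/s_n$ points of $Z_S$. Otherwise let $m\ge n$ be the largest index such that it meets $B_m$. Then $t\ge4^{m-1}$, and the ball contains at most $(m+1)^2$ points of $Z_S$.
\end{proof}

In particular $\{x_n:n\in\N\}$ is slim. So $\langle B_n\rangle$ is trivial, and we fix an aligned shadow $\langle B'_n\rangle$ of it.

A \emph{scale} is a sequence $s$ of positive reals with $s_n\to\infty$ and $s_n/n\to0$. An \emph{$s$-separated configuration} is a set $V=\bigcup_nV_n$, where $V_n$ is a nonempty $s_n$-separated subset of $B(x_n,t_n)$, and $s$ and $t$ are scales. A configuration is a system, and we always fix a shadow $(\langle F_j:j\in V'\rangle,\Phi_V)$ of it. Lemma~\ref{lem:functor}, applied to the inclusions $V_n\subseteq B_n$, splits $V'$ into finite sets $V'_n$ such that $F_j$ meets $B'_n$ for $j\in V'_n$, and
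\[
\Phi_V(V_S)=^*V'_S\qquad\text{for all }S\subseteq\N.
\]

A \emph{selector} of $V$ is a sequence $\langle v_n:n\in S\rangle$ with $S$ infinite and $v_n\in V_n$. Selectors of $V'$ are defined in the same way. An infinite set $A\subseteq V$ is almost equal to the range of a selector if and only if each of its subsets is almost equal to $A\cap V_S$ for some $S$. The domain of that selector is, modulo finite sets, the least $S$ with $A\subseteq^*V_S$. So $\Phi_V$ sets up a one-to-one correspondence
\[
\langle v_n:n\in S\rangle\longleftrightarrow\langle v'_n:n\in S\rangle
\]
between the selectors of $V$ and those of $V'$, modulo finite changes, and this correspondence respects restrictions. The sequence $\langle F_{v'_n}\rangle$ is an aligned shadow of $\langle\{v_n\}\rangle$. We shall often use that a statement holds for all points of $V_n$, for almost all $n$, as soon as it holds almost everywhere along every selector. The same goes for pairs of points, and for $V'$.

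Proposition~\ref{prop:slim} and Lemma~\ref{lem:radial} give the following.
\begin{itemize}
\item[$(*)$] Let $Z_n\subseteq V_n$ be nonempty and $t_n$-radial for $n\in S$, where $t_n\to\infty$. Then there is a map $f$ that sends $Z_n$ bijectively onto $\Phi_V(Z_S)\cap V'_n$ for almost all $n\in S$, and for every selector with $z_n\in Z_n$ we have $z'_n=f(z_n)$ for almost all $n$.
\end{itemize}
Our aim is to find such a map for a whole net.

\subsection*{Legible labels}

Call a function $c:V\to\N$ \emph{legible} if there is $c':V'\to\N$ such that, for every selector, $c'(v'_n)=c(v_n)$ for almost all $n$.

\begin{lemma}\label{lem:legible}
Let $V$ be an $s$-separated configuration and let $m\in\N$. A function $c:V\to\N$ is legible in each of the following cases.
\begin{enumerate}
\item $c\le\frac14\sqrt{s_n}$ on $V_n$.
\item $c\le s_n^m$ on $V_n$.
\item $c<2^{k_n}$ on $V_n$, where $1\le k_n\le s_n^m$ and $B(e,s_n/4)$ contains a $\sqrt{s_n}$-separated set of size $k_n$.
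\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $W$ is a configuration such that every $u\in W_n$ lies within $s_n/4$ of a point $\pi(u)\in V_n$. The balls $B(v,s_n/4)$, for $v\in V_n$ and $n\in\N$, form a system. Apply Lemma~\ref{lem:functor} to the inclusions of $V$ and of $W$ in this system. We get a finite-to-one map $\hat\pi:W'\to V'$ such that $\Phi_W(\pi^{-1}[A])=^*\hat\pi^{-1}[\Phi_V(A)]$ for all $A\subseteq V$. It sends $W'_n$ into $V'_n$ for almost all $n$. Moreover, if $\langle u_n\rangle$ is a selector of $W$ and $v_n=\pi(u_n)$, then $\hat\pi(u'_n)=v'_n$ for almost all $n$.

For (1) we write $c$ in unary. For each $v\in V_n$ put into $W_n$ the $c(v)+1$ points at distances $0,\lfloor\sqrt{s_n}\rfloor,2\lfloor\sqrt{s_n}\rfloor,\dots$ from $v$ on some geodesic that starts at $v$. Let $c'(j)=\max\{|\hat\pi^{-1}(j)|-1,0\}$. Given a selector $\langle v_n\rangle$, apply $(*)$ in $W$ to the sets $Z_n=\pi^{-1}(v_n)$. It yields $|\hat\pi^{-1}(v'_n)|=|Z_n|=c(v_n)+1$ for almost all $n$.

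For (2) and (3) we write $c$ in binary. Suppose that $c<2^{k_n}$ on $V_n$, and that $p_{n,1},\dots,p_{n,k_n}\in B(e,s_n/4)$ are $\sqrt{s_n}$-separated. The points $vp_{n,i}$ with $v\in V_n$ form a $\sqrt s$-separated configuration $W$. Put $b(vp_{n,i})=i$ if the $i$th binary digit of $c(v)$ is $1$, and $b(vp_{n,i})=0$ otherwise.

We claim that if $b$ is legible then so is $c$. Let $b'$ witness that $b$ is legible. For every selector $\langle v_n\rangle$ we have
\[
b[\pi^{-1}(v_n)]=b'[\hat\pi^{-1}(v'_n)]\qquad\text{for almost all }n.
\]
Indeed, if one of the two inclusions failed infinitely often, the failure would be witnessed by a selector of $W$ or of $W'$, and the corresponding selector on the other side would refute it. So we can let $c'(j)$ be the sum of $2^{i-1}$ over the nonzero $i\in b'[\hat\pi^{-1}(j)]$.

In case (2), take $k_n=\lfloor s_n^{1/5}\rfloor$ and place the $p_{n,i}$ along a geodesic. Then $b$ is legible by (1), applied to the scale $\sqrt s$. In case (3), $b$ is legible by (2).
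\end{proof}

\subsection*{Choosing the net}

Let $k(r)=\lceil\log_2\vol(r^4)\rceil$. Since $\vol$ grows at most exponentially, $k(r)\le r^5$ for large $r$. Call an integer $r$ \emph{roomy} if $B(e,r/4)\subseteq G$ contains a $\sqrt r$-separated set of size $k(r)$.

\begin{lemma}
There are infinitely many roomy integers.
\end{lemma}

\begin{proof}
If $G$ has polynomial growth then $k(r)=O(\log r)$, and a geodesic has enough room. In general, suppose that no large $r$ is roomy. A maximal $\sqrt r$-separated subset of $B(e,r/4)$ then shows that $\vol(r/4)\le r^5\vol(\sqrt r)$. Hence $\vol(t)\le t^6\vol(t^{2/3})$ for all large $t$. Iterating this gives $\vol(t)=O(t^{18})$, so the growth is polynomial after all, a contradiction.
\end{proof}

Choose roomy integers $r_n$ that tend to infinity so slowly that the numbers $R_n=R(r_n)$ satisfy
\[
R_n/n\to0\qquad\text{and}\qquad R_n^3\le d(e,B'_n)
\]
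for almost all $n$. Let $V_n$ be a maximal $r_n$-separated subset of $B(x_n,R_n)$ that contains $x_n$. This defines a configuration $V$.

We give $V$ a $w$-tight shadow, where $w$ has a constant value $w_n$ on $V_n$. For every selector, $\langle B(v_n,w_n)\rangle$ is then an aligned shadow of $\langle F_{v'_n}\rangle$. Lemma~\ref{lem:size} gives $\diam F_{v'_n}<w_n\vol(w_n)$ for almost all $n$. If $w$ is slow enough, we conclude that for almost all $n$
\begin{equation}\label{eq:small}
|F_j|\le r_n\qquad\text{for all }j\in V'_n.
\end{equation}
Choose a point $y(j)\in F_j$ for each $j\in V'$.

\subsection*{Distances}

\begin{lemma}\label{lem:distances}
Let $\langle u_n\rangle$ and $\langle v_n\rangle$ be selectors of $V$ with the same domain. Put $d_n=d(u_n,v_n)$ and $d'_n=d(y(u'_n),y(v'_n))$. Then for almost all $n$
\[
d'_n\le d_n^2\qquad\text{and}\qquad d_n\le(d'_n+2r_n)^{3/2}.
\]
\end{lemma}

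\begin{proof}
We may assume that $u_n\ne v_n$, so that $d_n\ge r_n$. A sequence of geodesics from $u_n$ to $v_n$ tends to infinity and touches $\langle F_{u'_n}\rangle$ and $\langle F_{v'_n}\rangle$. By Lemma~\ref{lem:touch} and \eqref{eq:small}, $d'_n\le(2d_n)^{3/2}+2r_n\le d_n^2$ for almost all $n$.

Now let $T_n$ be the union of $F_{u'_n}$, $F_{v'_n}$, and a geodesic from $y(u'_n)$ to $y(v'_n)$. It is connected and has at most $d'_n+2r_n$ points. These sets tend to infinity, because $T_n$ meets $B'_n$ and $d'_n\le4R_n^2$. They touch $\langle\{u_n\}\rangle$ and $\langle\{v_n\}\rangle$, so Lemma~\ref{lem:touch} gives the second inequality.
\end{proof}

\begin{lemma}\label{lem:dense}
For almost all $n$, every point of $B(y(x'_n),\sqrt{R_n})$ is within $r_n^2$ of some $y(j)$ with $j\in V'_n$.
\end{lemma}

\begin{proof}
Suppose that $z_n$ is a counterexample for infinitely many $n$. These points tend to infinity, so we may assume that they form a slim set. Just as for \eqref{eq:small}, this set has an aligned shadow $\langle P_n\rangle$ in $G$ with $|P_n|\le r_n$.

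Take the union of $F_{x'_n}$ and a geodesic from $y(x'_n)$ to $z_n$. These sets tend to infinity and touch $\langle\{x_n\}\rangle$ and $\langle P_n\rangle$. By Lemma~\ref{lem:touch}, for almost all $n$,
\[
d(x_n,P_n)\le(\sqrt{R_n}+r_n)^{3/2}\le R_n.
\]
So there is $v_n\in V_n$ within $r_n$ of $P_n$.

Next take the union of $P_n$ and a shortest path from $P_n$ to $v_n$. These sets have at most $2r_n$ points, and they touch $\langle\{z_n\}\rangle$ and $\langle F_{v'_n}\rangle$. Hence $d(z_n,y(v'_n))\le(2r_n)^{3/2}+r_n\le r_n^2$ for almost all $n$, a contradiction.
\end{proof}

\subsection*{Addresses}

So far $H$ acts only on selectors. We now show that it acts on the points of the net.

\begin{lemma}\label{lem:address}
There are maps $f_n:V_n\to V'_n$ such that, for every selector, $v'_n=f_n(v_n)$ for almost all $n$.
\end{lemma}

\begin{proof}
Greedily give each $v\in V_n$ a \emph{name} $c(v)<\vol(r_n^4)$, so that distinct points within distance $r_n^4$ of each other have different names. Since $r_n$ is roomy, Lemma~\ref{lem:legible}(3) shows that $c$ is legible, with witness $c'$ say.

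Call $i,j\in V'_n$ \emph{close} if $d(y(i),y(j))\le49r_n^2$. For almost all $n$ we have the following.
\begin{itemize}
\item[$(\dagger)$] Distinct elements of $V'_n$ that are close to a common element have different values under $c'$.
\end{itemize}
Indeed, counterexamples would form two selectors of $V'$. The corresponding selectors of $V$ would consist of distinct points with equal names. By Lemma~\ref{lem:distances} their distance would be at most $(100r_n^2)^{3/2}$, which is eventually less than $r_n^4$.

For each $v\in V_n$ we fix a \emph{route} $x_n=p_0,p_1,\dots,p_m=v$ in $V_n$, as foll. If $v=x_n$ then $m=0$. Otherwise let $m=\max\{1,\lfloor d(x_n,v)/(3r_n)\rfloor\}$ and take a geodesic from $x_n$ to $v$. For $0<i<m$ let $p_i\in V_n$ be within $r_n$ of the point of this geodesic at distance $3ir_n$ from $x_n$. Consecutive points of a route are at most $7r_n$ apart, and the distance from $x_n$ increases by at least $r_n$ at each step. In particular, a route is $r_n$-radial.

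The \emph{address} of $v$ is the sequence of names along its route. A \emph{copy} of the route is a sequence $j_0,\dots,j_m$ in $V'_n$ such that $j_0=x'_n$, consecutive terms are close, and $c'(j_i)=c(p_i)$ for all $i$. By $(\dagger)$ and induction on $i$, a route has at most one copy. If it has one, put $f_n(v)=j_m$. Otherwise define $f_n(v)$ arbitrarily.

Let $\langle v_n:n\in S\rangle$ be a selector, let $Z_n$ be the route of $v_n$, and let $f$ be the map provided by $(*)$. Along every selector with $z_n\in Z_n$ we have $z'_n=f(z_n)$ almost everywhere. By the legibility of $c$ and by Lemma~\ref{lem:distances}, the following therefore hold for almost all $n\in S$:
\begin{itemize}
\item $f(x_n)=x'_n$ and $f(v_n)=v'_n$;
\item $c'(f(z))=c(z)$ for all $z\in Z_n$;
\item $f$ maps consecutive points of $Z_n$ to close points.
\end{itemize}
So $f$ maps the route of $v_n$ to its copy, and $f_n(v_n)=f(v_n)=v'_n$.
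\end{proof}

\subsection*{Conclusion}

Every selector of $V'$ corresponds to a selector of $V$, so $f_n$ is onto for almost all $n$. By Lemmas~\ref{lem:distances} and~\ref{lem:address}, for almost all $n$ the map $h_n=y\circ f_n$ satisfies
\[
d(h_n(u),h_n(v))\le d(u,v)^2\qquad\text{and}\qquad d(u,v)\le\bigl(d(h_n(u),h_n(v))+2r_n\bigr)^{3/2}
\]
for \emph{all} $u,v\in V_n$. Also $h_n(x_n)=y(x'_n)$. Fix a large $n$ for which all this holds, along with the conclusion of Lemma~\ref{lem:dense}.

For $x\in B(e,R_n)$ let $v(x)$ be a point of $V_n$ nearest to $x_nx$, and put
\[
g(x)=h_n(x_n)^{-1}\,h_n(v(x)).
\]
Then $g(e)=e$. Since $d(x_nx,v(x))\le r_n$, the two inequalities above give (E1) and (E2), and Lemma~\ref{lem:dense} gives (E3). So $g$ is an $(r_n,R(r_n))$-equivalence. This contradicts the choice of $R(r_n)$, and Theorem~\ref{thm:main} is proved. \qed

\section{Autohomeomorphisms of $G^*$ that commute with the action}\label{sec:action}

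Let $G$ be finitely generated and not virtually cyclic, and let $h$ be an autohomeomorphism of $G^*$ that commutes with the right action. Define an automorphism $\Phi$ of $\pow(G)/\fin$ by $h[A^*]=\Phi(A)^*$. Then $\Phi(Ag)=^*\Phi(A)g$ for all $A\subseteq G$ and $g\in G$. The following lemma takes the place of Proposition~\ref{prop:slim}.

\begin{lemma}\label{lem:comb}
If $Z\subseteq G$ is infinite and meets every sphere around $e$ in at most two points, then $\Phi$ is trivial on $Z$.
\end{lemma}

\begin{proof}
Every finite $K$ satisfies $|Z\cap K|\le2(1+\diam K)$. Let $b(K)$ be the number of edges that leave $K$. We claim that there is an integer $M$ such that $|Z\cap K|\le M\,b(K)$ for all finite $K$.

For type (P) we may assume, as before, that $K$ and $G\setminus K$ are connected. Then $\diam K\le2\ell\,b(K)$ by Lemma~\ref{lem:cuts}, and the claim follows. For type (S) note that a random walk that starts in $K$ almost surely visits $\partial K$. Hence
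\[
|Z\cap K|\le\sum_{x\in\partial K}\sum_{t\ge0}\sum_{z\in Z}p_t(z,x)\le|\partial K|\sum_{t\ge0}2(1+2t)\,C(1+t)^{-5},
\]
and the claim follows again.

Give every edge capacity $M$. As in the proof of Lemma~\ref{lem:linkage}, Menger's theorem and a pointwise limit provide rays $\langle p(z,m):m\in\N\rangle$ in $G$, with $p(z,0)=z$ for $z\in Z$, such that no edge is used more than $M$ times. The fibres of $p$ have bounded size. So for some $k$ we can identify $I=Z\times\N$ with a subset of $G\times\{0,\dots,k\}$, in such a way that $p$ is the projection to $G$ and $Z\times\{0\}$ is identified with itself.

Let $\Phi$ act on each of the $k+1$ copies of $G$, and let $J=\Phi(I)$. The set $I$ splits into finitely many pieces on each of which $\sigma$ has the form $(x,i)\mapsto(xs,j)$, with $s$ a generator. Define $\tau$ by the same formula on the $\Phi$-image of each piece. Since $\Phi$ commutes with right translations, the restriction of $\tau$ to a suitable cofinite subset of $J$ satisfies the hypotheses of Lemma~\ref{lem:rays}.
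\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:action}]
Join each $x\ne e$ to one of its neighbours nearer to $e$. This gives a spanning tree with root $e$. Let $\Omega$ be the set of its infinite branches. Give $G\cup\Omega$ the usual compact metrizable topology, in which a vertex or a branch is near $\gamma\in\Omega$ if its path from $e$ shares a long initial segment with $\gamma$.

Fix $\gamma\in\Omega$. Let $Z\supseteq\gamma$ be a subtree that has no other infinite branch and meets every sphere around $e$ in at most two points. By Lemma~\ref{lem:comb} some injection $f$ induces $\Phi$ on $Z$. For each generator $s$, the maps $z\mapsto f(zs)$ and $z\mapsto f(z)s$ act in the same way, modulo finite sets, on the subsets of $Z\cap Zs^{-1}$. So they agree almost everywhere on that set. Thus $f(z)z^{-1}$ takes the same value at the two ends of almost every edge of $Z$, and so it is almost constant on $Z$. The constant, $a_\gamma$ say, is determined by the action of $\Phi$ on the subsets of $\gamma$, and hence it does not depend on $Z$.

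Every infinite set that converges to $\gamma$ has an infinite subset that lies in such a subtree: choose its points one at a time, so that the path to each follows $\gamma$ beyond the level of the previous one. So if $A$ converges to $\gamma$, then $h$ agrees with left translation by $a_\gamma$ on a dense subset of $A^*$, and therefore on all of $A^*$.

We claim that $\gamma\mapsto a_\gamma$ is locally constant. If not, there are distinct branches $\gamma_n\to\gamma$ such that $a_n=a_{\gamma_n}$ differs from $a=a_\gamma$ for every $n$. Choosing one point at a time, find infinite sets $A_n\subseteq\gamma_n$ such that the sets $a_nA_n$ and $aA_n$, for $n\in\N$, are all pairwise disjoint. Let $A=\bigcup_nA_n$. Since $a_nA_n=^*\Phi(A_n)\subseteq^*\Phi(A)$, there is a set $B\subseteq\Phi(A)$ that consists of one point from each $a_nA_n$.

The set $D=\Phi^{-1}(B)$ is almost contained in $A$ and almost disjoint from every $A_n$. So it converges to $\gamma$, and $B=^*aD\subseteq^*aA$. But $B$ is infinite and disjoint from $aA$. This proves the claim.

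By compactness there is an $m$ such that $a_\gamma$ depends only on the $m$th vertex of $\gamma$. Consider the finitely many infinite subtrees that lie above vertices of level $m$. They cover almost all of $G$. Every infinite subset of one of them has an infinite subset that converges to a branch, so on the remainder of each subtree $h$ is a left translation. Thus $h$ is induced by a finite-to-one map, which must be an almost bijection, and $h$ is trivial.

Finally, let $U_a=\{p\in G^*:h(p)=ap\}$. These sets are closed and invariant under the right action, and finitely many of them cover $G^*$. They are pairwise disjoint, because a permutation without fixed points fixes no ultrafilter. So they are clopen and invariant. An invariant clopen set is the remainder of a set with finite edge boundary. If $G$ has one end, then one of the $U_a$ is therefore all of $G^*$.
\end{proof}

\begin{remark}
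Theorem~\ref{thm:main} does not assert that every homeomorphism $\nu G\to\nu G'$ is induced by a quasi-isometry. The quasi-isometry that we find is a limit of maps between far-away balls.

One may think of the proofs as a postal service. A homeomorphism of remainders is free to scramble finite sets, but it must deliver infinite rays intact. Whatever can be tied to a ray of its own is delivered along with it. A net has too many points for each to be given a ray, but the few signposts on the way to any one point can be, and the signposts suffice to find the point again. In $\Z$ there are only two roads to infinity, and that leaves room for the order-reversing autohomeomorphism of \cite{BDH}.
\end{remark}

\end{document}
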